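\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\dd}{\mathbf d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A gap theorem for the squeezing function]{A gap theorem for the squeezing function and a pinching theorem for symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Riemannian manifold whose curvature is pointwise close to that of an irreducible noncompact symmetric space of rank at least three is diffeomorphic to a quotient of that space. No bound on the diameter, volume or injectivity radius is needed. We deduce a gap theorem for the squeezing function modelled on a bounded symmetric domain, and show that the bound on the rank is sharp.
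\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\mathbb C^n$ be a bounded symmetric domain, realized as a convex circled domain. For a bounded domain $\Omega\subset\mathbb C^n$ and $z\in\Omega$, put
$$
S^D_\Omega(z):=\sup\{r>0: rD\subset f(\Omega)\},
$$
the supremum being taken over all injective holomorphic maps $f:\Omega\to D$ with $f(z)=0$. For $D=\mathbb B^n$ this is the squeezing function of Deng, Guan and Zhang \cite{DGZ}. Other models were introduced in \cite{RY}.

A basic problem is to decide what is forced on $\Omega$ when its squeezing function is close to $1$. For the ball, Forn\ae ss and Wold \cite{FW} proved that $S^{\mathbb B^n}_\Omega(z)\geq 1-C\dist(z,b\Omega)$ on every strictly pseudoconvex domain of class $\mathcal C^4$. Converse results recover strict pseudoconvexity when the boundary is of class $\mathcal C^{2,\alpha}$; see Zimmer \cite{Zim} for convex domains and Qin \cite{Qin} for pseudoconvex ones. The ball itself is recovered from a faster rate of convergence at a $\mathcal C^2$ boundary \cite{DFW}, but no uniform bound $S^{\mathbb B^n}_\Omega\geq1-\epsilon$ determines the complex structure. We show that in higher rank such a bound does determine it, with no assumption on the boundary.

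\begin{theorem}\label{gap}
Let $D\subset\mathbb C^n$ be a bounded symmetric domain all of whose irreducible factors have rank at least $3$. There is an $\epsilon=\epsilon(D)>0$ with the following property. If $\Omega\subset\mathbb C^n$ is a bounded domain and
$$
S^D_\Omega(z)\geq 1-\epsilon\quad\text{for all }z\in\Omega,
$$
then the universal cover of $\Omega$ is biholomorphic to $D$.
\end{theorem}

This follows from a theorem in Riemannian geometry, which is our main result. To state it we need some notation.

\begin{itemize}
\item $(X,g_X)$ is a symmetric space of noncompact type with base point $o$. Its factors are scaled so that $\Ric(g_X)=-g_X$.
\item $R_X$ is its curvature tensor at $o$, and $\mathcal O$ is the orbit of $R_X$ under the orthogonal group of $T_oX$.
\item For a Riemannian manifold $(M,g)$ with $\dim M=\dim X$ and curvature tensor $R$, we read $R$ in any orthonormal frame and set
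$$
e_0(g):=\sup_M\dist(R,\mathcal O).
$$
\end{itemize}

\begin{theorem}\label{pinching}
Suppose that all irreducible factors of $X$ have rank at least $3$. For every $\eta>0$ there is an $\epsilon=\epsilon(X,\eta)>0$ such that the following holds for every complete connected $(M,g)$ with $e_0(g)\leq\epsilon$.
\begin{itemize}
\item[(i)] There is a smooth metric $g_*$ on $M$, locally isometric to $X$, with
$$
(1+\eta)^{-1}g\leq g_*\leq(1+\eta)g.
$$
In particular $M$ is diffeomorphic to $\Gamma\backslash X$ for a discrete group $\Gamma$ of isometries acting freely.
\item[(ii)] If $X$ is a bounded symmetric domain and $(M,g)$ is K\"ahler, then the universal cover of $M$ is biholomorphic to $X$.
\end{itemize}
\end{theorem}

The closest earlier work is that of Min-Oo and Ruh. They proved pinching theorems for models of compact type \cite{MR1}, and for compact manifolds close to a model of noncompact type, with a constant depending on the diameter \cite{MR2}. For real and complex hyperbolic models some such dependence is necessary, by the examples of Gromov and Thurston \cite{GT} and of Farrell and Jones \cite{FJ}. In Theorem \ref{pinching} the constant does not depend on $M$, which may be noncompact or collapsed. We know of no earlier theorem of this kind for a model of noncompact type. The rigidity theorems of Kleiner and Leeb \cite{KL} and of Bamler \cite{Bam} start from a global comparison with a symmetric space, which is what we have to construct. We use Bamler's theorem to pass from (i) to (ii).

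In Section \ref{example} we show that Theorem \ref{gap} and Theorem \ref{pinching}(ii) fail for balls and for Lie balls, which have rank one and two. We do not decide what happens for the other domains of rank two.

\section{Proof of Theorem \ref{gap}}

We multiply all Bergman metrics by the constant for which that of $D$ satisfies $\Ric=-g$, and we take $X=D$. For the ball the next lemma is known, see \cite{Zh}, and the general case is no harder.

\begin{lemma}\label{bergman}
Let $D$ be any bounded symmetric domain. For every $\epsilon>0$ there is an $r<1$ such that if $S^D_\Omega>r$ on $\Omega$, then the Bergman metric $g$ of $\Omega$ is complete and $e_0(g)\leq\epsilon$.
\end{lemma}

\begin{proof}
Suppose that $r_jD\subset\Omega_j\subset D$ and $r_j\to1$. On the diagonal of $r_jD$ the Bergman kernels satisfy $K_D\leq K_{\Omega_j}\leq K_{r_jD}$. Since $|K(z,w)|^2\leq K(z,z)K(w,w)$, the kernels $K_{\Omega_j}$ form a normal family of holomorphic functions of $(z,\bar w)$. Every limit agrees with $K_D$ on the diagonal, and hence everywhere. So the Bergman metrics converge smoothly on compact sets to that of $D$.

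For large $j$, the curvature tensor of $\Omega_j$ at $0$ is therefore within $\epsilon$ of $\mathcal O$, and the closed Bergman ball of radius $1$ about $0$ is compact. By biholomorphic invariance, both statements hold at every point of $\Omega$ when $r$ is close enough to $1$. The second one gives completeness.
\end{proof}

\emph{Proof of Theorem \ref{gap}:}
The Bergman metric is K\"ahler, so Lemma \ref{bergman} allows us to apply Theorem \ref{pinching}(ii).
$\hfill\square$

\section{Proof of Theorem \ref{pinching}}

Let $G$ be the full isometry group of $X$, let $K$ be the stabilizer of $o$, and let $\g=\kk\oplus\p$ be the Cartan decomposition. Then $\p=T_oX$, and $K$ is the group of orthogonal maps of $\p$ which fix $R_X$. We fix a $K$-invariant inner product on $\g$. Unless otherwise stated, constants depend only on $X$. For $m\geq1$ we set
$$
e_m(g):=e_0(g)+\sum_{j=1}^m\sup_M|\nabla^jR|.
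$$

Following Min-Oo and Ruh, we will deform an almost flat Cartan connection to a flat one. A \emph{Cartan connection} on a principal $K$-bundle $P\to M$ is an equivariant $\g$-valued $1$-form $\omega$ which reproduces the generators of the $K$-action and is an isomorphism on each tangent space. Its curvature is
$$
\kappa=d\omega+\tfrac12[\omega,\omega].
$$
The component $\omega_\p$ defines a metric $g_\omega$ on $M$, and $\omega_\kk$ defines a metric connection $\nabla^\omega$. The tensor on $M$ given by $R_X$ is parallel for $\nabla^\omega$. The torsion of $\nabla^\omega$ is $\kappa_\p$ and its curvature is $R_X+\kappa_\kk$.

By a \emph{$q$-form} on $P$ we will mean a smooth, horizontal, equivariant, $\g$-valued $q$-form, such as $\kappa$. Using $\omega$ we regard it as a function $c:P\to\Lambda^q\p^*\otimes\g$. We let $\|c\|_m$ be the largest sup norm of the derivatives of $c$ of order at most $m$ along the fields $\omega^{-1}(\xi)$, with $\xi$ in a fixed basis of $\g$. Vertical derivatives act algebraically, so this is uniformly equivalent to the $\mathcal C^m$-norm defined by $\nabla^\omega$.

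\begin{lemma}\label{dictionary}
\begin{itemize}
\item[(i)] If $\|\kappa\|_4\leq1$, then $e_3(g_\omega)\leq C\|\kappa\|_4$.
\item[(ii)] If $e_{12}(g)$ is small enough, then $g=g_\omega$ for a Cartan connection with $\|\kappa\|_{10}\leq Ce_{12}(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nabla$ be the Levi-Civita connection of $g_\omega$. The tensor $\tau=\nabla-\nabla^\omega$ and the torsion $\kappa_\p$ determine each other linearly, and
\begin{equation}\label{curv}
R=R_X+\kappa_\kk+(\text{terms linear in }\nabla^\omega\tau\text{ or quadratic in }\tau).
\end{equation}
This gives (i).

For (ii), let $\hat R$ be the image of $R$ under the nearest point projection to the compact manifold $\mathcal O$. The orthonormal frames in which $\hat R=R_X$ form a principal $K$-bundle $P$. Let $\omega_\p$ be the solder form. Decompose the Levi-Civita form on $P$ as $\omega_\kk+\tau$ according to $\mathfrak{so}(\p)=\kk\oplus\kk^\perp$. Then $\nabla\hat R=\tau\cdot\hat R$. The map $\xi\mapsto\xi\cdot R_X$ is injective on $\kk^\perp$, so $\tau$ is a linear function of $\nabla\hat R$ with coefficients depending smoothly on $\hat R$. Hence $\tau$ and $R-\hat R$ are bounded by $Ce_{12}(g)$ in $\mathcal C^{11}$, and \eqref{curv} gives (ii).
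\end{proof}

The proof of the theorem rests on three estimates:
\begin{itemize}
\item[(a)] a solution of the linearized equation on $X$ with bounds in sup norms,
\item[(b)] a correction of $\omega$ which makes $\kappa$ much smaller but loses derivatives,
\item[(c)] a smoothing of the metric which restores the derivatives.
\end{itemize}
The rank enters in (a).

\subsection{Estimate (a)}

The flat model is $P=G$ with its Maurer--Cartan form $\omega_0$. Let $\mathcal E^q$ be the space of $q$-forms on $G$ for which all the norms $\|\cdot\|_m$ are finite. It is a complex with differential
$$
\dd c=dc+[\omega_0,c].
$$
The left translations $l_\gamma$, $\gamma\in G$, preserve $\dd$ and the norms.

A linear operator $L$ between these spaces has \emph{order $m$} if $\|Lc\|_j\leq C_j\|c\|_{j+m}$ for all $j$. It has \emph{range $T$} if the value of $Lc$ over any $x\in X$ depends only on $c$ over the ball of radius $T$ about $x$. For a subgroup $G'\subset G$, we call $L$ \emph{$G'$-admissible of order $m$} if it is the limit, in each of these operator norms, of a sequence of $G'$-equivariant operators of order $m$ and finite range. Compositions of admissible operators are admissible, and the orders add.

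Let $\g=\kk\oplus\fa\oplus\n$ be an Iwasawa decomposition and put $\s=\fa\oplus\n$. Let $\alpha_1,\dots,\alpha_r$ be the simple restricted roots and $H_1,\dots,H_r$ the dual basis of $\fa$. We write $\mu\leq0$ if $\mu\in\fa^*$ and $\mu(H_i)\leq0$ for all $i$.

\begin{lemma}\label{kostant}
For $q\leq2$ the Lie algebra cohomology $H^q(\n,\g)$ has no $\fa$-weight $\mu\leq0$.
\end{lemma}

\begin{proof}
Choose a Cartan subalgebra of $\g_{\mathbb C}$ containing $\fa$, with a compatible order. Each simple root then restricts on $\fa$ to zero or to some $\alpha_i$. By Kostant's theorem \cite{Kos}, every $\fa$-weight $\mu$ of $H^q(\n,\g)$ is the restriction of some
$$
w(\lambda+\rho)-\rho.
$$
Here $\lambda$ is the highest root of a simple ideal of $\g_{\mathbb C}$, $\rho$ is half the sum of the positive roots, and $w$ is a product of $q$ simple reflections. Therefore $\mu-\lambda|_\fa$ is a combination of at most $q$ of the $\alpha_i$.

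Now $\lambda|_\fa$ is the highest restricted root of a simple ideal of $\g$. That ideal has real rank at least $3$, so $\lambda(H_i)>0$ for at least three indices $i$. For one of these indices, $\mu(H_i)=\lambda(H_i)>0$.
\end{proof}

The next lemma is an analogue for bounded forms of the vanishing theorem below the rank of Borel--Wallach and Zuckerman \cite{BW,Zuc}. The proof combines integration along contracting flows, as in Pansu's work on $L^p$-cohomology \cite{Pan}, with the algebraic reduction that underlies Bernstein--Gelfand--Gelfand sequences \cite{CSS}. We write $[\dd,h]=\dd h+h\dd$.

\begin{lemma}\label{homotopy}
There are $AN$-admissible operators $h:\mathcal E^q\to\mathcal E^{q-1}$ of order $0$ such that $[\dd,h]=1$ on $\mathcal E^q$ for $q\leq2$.
\end{lemma}

\begin{proof}
The subgroup $AN$ is a section of $G\to X$. Pulling back to it identifies $\mathcal E^\bullet$ with the Chevalley--Eilenberg complex
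$$
\Lambda^\bullet\s^*\otimes\g\otimes\mathcal C^\infty_b(AN),
$$
where $\mathcal C_b^\infty$ consists of the functions all of whose left invariant derivatives are bounded. The norms are equivalent because $\g=\kk\oplus\s$.

We first enlarge the coefficients. Take a basis of $\s$ consisting of the $H_i$ and of root vectors $Z_\nu\in\n$, and view its elements as left invariant vector fields. Let $W_m$ be the space of distributions $\sum_{|I|\leq m}Z^If_I$, where the $Z^I$ are monomials in this basis and the $f_I$ are bounded continuous functions. The norm is the infimum of $\sum\sup|f_I|$ over all such representations. Put
$$
W=\bigcup_mW_m,\qquad \mathcal W=\Lambda^\bullet\s^*\otimes\g\otimes W.
$$
We grade $\mathcal W$ by the $\fa$-weights $\mu$ of the finite dimensional factor. With $\vartheta^\nu$ dual to $Z_\nu$,
\begin{equation}\label{split}
\dd=\partial+\dd',\qquad
\dd'=\sum_\nu\vartheta^\nu\wedge Z_\nu+\sum_i\alpha_i\wedge\mathcal L_i.
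\end{equation}
Here $\partial$ is the differential of the finite dimensional complex $\Lambda^\bullet\n^*\otimes\g$, the $Z_\nu$ act on $W$, and $\mathcal L_i=[\dd,\iota_{H_i}]$ acts as $\mu(H_i)+H_i$ in weight $\mu$. The first sum in \eqref{split} lowers the weight by positive roots, and the other terms preserve it. Hence the sum $\mathcal F_i$ of the components with $\mu(H_i)\leq0$ is a subcomplex.

\emph{Step 1: removing the positive weights.}
Let $(\mathsf r_tf)(x)=f(xe^{tH_i})$. If $\nu_I$ is the sum of the roots occurring in $Z^I$, then
$$
\mathsf r_tZ^If=e^{t\nu_I(H_i)}Z^I\mathsf r_tf,\qquad \nu_I(H_i)\geq0.
$$
So $\mathsf r_t$ has norm at most $1$ on every $W_m$ when $t\leq0$. For $b>0$ the operator $b+H_i$ is therefore invertible on $W$, with inverse
\begin{equation}\label{resolvent}
(b+H_i)^{-1}=\int_{-\infty}^0e^{bt}\,\mathsf r_t\,dt.
\end{equation}
This inverse is bounded on each $W_m$. Truncating the integral at $-T$ changes it by at most $e^{-bT}/b$ in operator norm.

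Define $h_i=\iota_{H_i}\mathcal L_i^{-1}$ on the components with $\mu(H_i)>0$, and $h_i=0$ on $\mathcal F_i$. On the quotient $\mathcal W/\mathcal F_i$ the operator $\mathcal L_i$ is invertible and commutes with $\dd$. Thus $[\dd,h_i]=1$ there, and the chain map
$$
Q_i=1-[\dd,h_i]
$$
takes its values in $\mathcal F_i$. It preserves every $\mathcal F_j$, since $h_i$ preserves weights. Consequently $Q_1\cdots Q_r$ takes its values in $\mathcal F=\bigcap_i\mathcal F_i$, the sum of the components of weight $\mu\leq0$.

\emph{Step 2: removing the remaining weights.}
By Lemma \ref{kostant} there is a weight preserving linear map $\sigma$ of degree $-1$ on $\Lambda^\bullet\n^*\otimes\g$ such that $\partial\sigma+\sigma\partial=1$ in degrees at most $2$ and weights $\mu\leq0$. We let it act on $\mathcal W$ through $\Lambda^\bullet\s^*=\Lambda^\bullet\n^*\otimes\Lambda^\bullet\fa^*$, and put $Q_0=1-[\dd,\sigma]$. On $\mathcal F$, in degrees at most $2$,
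$$
Q_0=-(\dd'\sigma+\sigma\dd').
$$
Each term on the right strictly decreases the integer
$$
\mu(H_1+\dots+H_r)-(\text{the degree in }\Lambda^\bullet\fa^*),
$$
which takes finitely many values. So for some $\ell$ we have $Q_0^\ell Q_1\cdots Q_r=0$ in degrees at most $2$.

If $Q=1-[\dd,a]$ and $Q'=1-[\dd,a']$, then $QQ'=1-[\dd,a+Qa']$. We thus obtain a noncommutative polynomial $h'$ in $\dd,\sigma,h_1,\dots,h_r$ such that $[\dd,h']=1$ in degrees at most $2$. For some $m$ it is bounded from forms with coefficients in $W_0$ to forms with coefficients in $W_m$.

\emph{Step 3: regularization.}
Let $U$ be the action of $AN$ on $\mathcal W$ by the coadjoint action, the adjoint action and right translation on the three factors. It commutes with $\dd$, and Cartan's formula gives
$$
\tfrac d{dt}U(e^{tY})=[\dd,\iota_Y]U(e^{tY}),\qquad Y\in\s.
$$
Choose $\varphi\in\mathcal C_c^\infty(\s)$, supported near $0$ and with integral $1$, and set
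$$
\Pi=\int\varphi(Y)U(e^Y)\,dY,\qquad
h_0=-\int\varphi(Y)\int_0^1\iota_YU(e^{tY})\,dt\,dY.
$$
Then $[\dd,h_0]=1-\Pi$, and $h_0$ has order $0$ and finite range. The chain map $\Pi$ is a convolution with a smooth compactly supported kernel. By integration by parts it is bounded from each $W_m$ to each of the norms $\|\cdot\|_j$.

The operator $h=h_0+\Pi h'$ therefore has order $0$ and satisfies $[\dd,h]=1$ in degrees at most $2$. Everything commutes with left translation by $AN$. Truncating the integrals \eqref{resolvent} gives the required approximations of finite range.
\end{proof}

To use such an operator on $M$, we must make it independent of the Iwasawa decomposition. Averaging does not commute with $\dd$, so we proceed one degree at a time.

\begin{lemma}\label{equivariant}
There are $G$-admissible operators $B_2:\mathcal E^2\to\mathcal E^1$ and $B_3:\mathcal E^3\to\mathcal E^2$, of orders $1$ and $2$, such that $\dd B_2+B_3\dd=1$ on $\mathcal E^2$.
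\end{lemma}

\begin{proof}
Let $L$ be $AN$-admissible. The operator $L_\gamma=(l_\gamma^*)^{-1}Ll_\gamma^*$ has the same norms as $L$ and depends only on the coset $\gamma AN$. Define
$$
(\overline Lc)(x)=\int_K(L_{xk}c)(x)\,dk,\qquad x\in G,
$$
with $dk$ the Haar probability measure. Then $\overline L$ is $G$-equivariant and $\overline{L\dd}=\overline L\dd$. If $L$ is already $G$-equivariant, then $\overline L=L$.

Identify $G/AN$ with $K$. A change of variables gives
$$
(\overline Lc)(x)=\int_K\psi(x,k)(L_kc)(x)\,dk
$$
with a smooth Jacobian $\psi$. This bounds the derivatives of $\overline Lc$ at the identity, and by equivariance everywhere. So averaging is continuous in our operator norms. It also preserves the range. Hence $\overline L$ is $G$-admissible of the same order as $L$.

Set $B_0=0$ and $B_{q+1}=\overline{(1-\dd B_q)h}$ for $q=0,1,2$. We claim that $B_{q+1}\dd=1-\dd B_q$ on $\mathcal E^q$. The claim in degree $q-1$ implies $(1-\dd B_q)\dd=0$ on $\mathcal E^{q-1}$, an identity which is vacuous for $q=0$. By Lemma \ref{homotopy},
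$$
B_{q+1}\dd=\overline{(1-\dd B_q)(1-\dd h)}=\overline{1-\dd B_q}=1-\dd B_q.
$$
This proves the claim. The orders of $B_1,B_2,B_3$ are $0,1,2$.
\end{proof}

\subsection{Estimate (b)}

\begin{lemma}\label{correction}
For every $\theta>0$ there are $\delta_\theta,C_\theta>0$ with the following property. Let $\omega$ be a Cartan connection such that $g_\omega$ is complete and $\delta:=\|\kappa\|_{10}\leq\delta_\theta$. Then there is a $1$-form $\beta$ with $\|\beta\|_5\leq C_\theta\delta$ such that $\omega'=\omega+\beta$ is a Cartan connection whose curvature satisfies
$$
\|\kappa'\|_4\leq\theta\delta
$$
in the norm defined by $\omega'$.
\end{lemma}

\begin{proof}
Let $\theta'>0$. By Lemma \ref{equivariant} there are $G$-equivariant operators $B,B'$, of orders $1,2$ and of some finite range $T$, such that
\begin{equation}\label{approx}
\|c-\dd Bc-B'\dd c\|_4\leq\theta'\|c\|_7,\qquad c\in\mathcal E^2.
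\end{equation}
In this proof the constants in $O(\cdot)$ may depend on $\theta'$, while $C$ does not. We write $G_t$ for the part of $G$ over the closed ball of radius $t$ about $o$.

For $Y\in\p$ let $\phi_Y$ be the time one flow of $\omega^{-1}(Y)$. It exists because $g_\omega$ is complete and $K$ is compact. For $p\in P$ define
$$
\Phi_p:G\to P,\qquad \Phi_p(e^Yk)=\phi_Y(p)k\quad(Y\in\p,\ k\in K).
$$
This map is $K$-equivariant, and $\Phi_{pk}=\Phi_p\circ l_k$. We can write $\Phi_p^*\omega=\omega_0+a_p$ for a $1$-form $a_p$.

For $Y,Z\in\p$, the structure equation shows that $w(t)=\omega(\partial_s|_{s=0}\phi_{t(Y+sZ)}(p))$ solves
$$
\dot w=Z-[Y,w]+\kappa_{\phi_{tY}(p)}(Y,w_\p),\qquad w(0)=0.
$$
The same equation with $\kappa=0$ describes $\omega_0$. The derivatives of order $j$ of $Y\mapsto\kappa(\phi_Y(p))$ are controlled by $\|\kappa\|_j$ and by the derivatives of $\Phi_p^*\omega$ of order less than $j$. Induction and Gronwall's inequality give
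\begin{equation}\label{gauge}
a_p=O(\delta)\quad\text{in }\mathcal C^{10}(G_{T+5}),
\end{equation}
uniformly in $p$. For small $\delta$, the map $\Phi_p$ is thus a local diffeomorphism on $G_{T+5}$. We will not need it to be injective.

Put $\kappa_p=\Phi_p^*\kappa=\dd a_p+\frac12[a_p,a_p]$. By \eqref{gauge}, the norms defined by $\omega_0$ and by $\omega_0+a_p$ agree up to a factor $1+O(\delta)$. So on $G_{T+5}$ we have
\begin{equation}\label{pulled}
\|\kappa_p\|_7\leq\delta+O(\delta^2),\qquad \|\dd\kappa_p\|_7=O(\delta^2).
\end{equation}
We define
$$
\beta(p)=-(B\kappa_p)(e)\in\p^*\otimes\g,
$$
where $e$ is the identity of $G$. This is the value on $\kappa_p$ of a fixed distribution of order at most $1$ supported in $G_T$, so it is smooth in $p$. It is equivariant because $\kappa_{pk}=l_k^*\kappa_p$. Hence it defines a $1$-form on $P$.

We claim that
\begin{equation}\label{transplant}
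\Phi_p^*\beta=-B\kappa_p+O(\delta^2)\quad\text{in }\mathcal C^5(G_1).
\end{equation}
For $x\in G_1$ define $\Psi_x:G_{T+1}\to G_{T+3}$ in the same way as $\Phi_p$, using the connection $\omega_0+a_p$ and the starting point $x$. For the connection $\omega_0$ this construction gives $l_x$. By \eqref{gauge}, the map $(x,y)\mapsto\Psi_x(y)$ is therefore $O(\delta)$-close to $(x,y)\mapsto xy$ in $\mathcal C^8$. If $p'=\Phi_p(x)$, uniqueness of integral curves gives $\Phi_{p'}=\Phi_p\circ\Psi_x$. Hence
$$
\kappa_{p'}=\Psi_x^*\kappa_p=l_x^*\kappa_p+O(\delta^2)
$$
in $\mathcal C^6$, jointly in $(x,y)\in G_1\times G_{T+1}$. Since $B$ commutes with $l_x^*$, we get
$$
\beta(\Phi_p(x))=-(B\kappa_p)(x)+O(\delta^2)\quad\text{in }\mathcal C^5(G_1).
$$
Passing from the frame $\omega_0+a_p$ to the frame $\omega_0$ adds another error $O(\delta^2)$. This proves \eqref{transplant}.

In particular $\|\beta\|_5=O(\delta)$, and $\omega'$ is a Cartan connection for small $\delta$. With $\beta_p=\Phi_p^*\beta$, its curvature satisfies
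\begin{align*}
\Phi_p^*\kappa'&=\kappa_p+\dd\beta_p+[a_p,\beta_p]+\tfrac12[\beta_p,\beta_p]\\
&=\kappa_p-\dd B\kappa_p+O(\delta^2)\quad\text{in }\mathcal C^4(G_1).
\end{align*}
Let $\chi$ be a cutoff function on $X$ whose lift equals $1$ on $G_{T+2}$ and is supported in $G_{T+5}$. Mollifying a characteristic function, we may take its derivatives bounded independently of $T$. Apply \eqref{approx} to $\chi\kappa_p$ and use \eqref{pulled}. This bounds $\Phi_p^*\kappa'$ by $C\theta'\delta+O(\delta^2)$ in $\mathcal C^4(G_1)$.

Since $\Phi_p^*\omega'-\omega_0=O(\delta)$ in $\mathcal C^5(G_1)$ and $p$ is arbitrary, $\|\kappa'\|_4\leq C\theta'\delta+O(\delta^2)$. We choose first $\theta'$ and then $\delta_\theta$ small enough.
\end{proof}

\subsection{Estimate (c)}

We use the normalized Ricci flow
\begin{equation}\label{flow}
\partial_tg=-2(\Ric+g).
\end{equation}
Let $g$ be complete with $e_0(g)\leq1$. By Shi's theorem \cite{Shi1} there is a complete solution on a fixed interval $[0,t_0]$ with $|\nabla^jR|\leq C_jt^{-j/2}$. If $e_3(g)\leq1$, then $|\nabla^jR|\leq C$ on all of $[0,t_0]$ for $j\leq3$. The maximum principle holds for bounded subsolutions along this flow. For the last two facts see \cite[Chapters 12 and 14]{Chow}. We write $\tilde g$ for the metric at time $t_0$.

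\begin{lemma}\label{smoothing}
\begin{itemize}
\item[(i)] If $e_3(g)\leq1$, then $e_{12}(\tilde g)+\|\tilde g-g\|_{\mathcal C^3(g)}\leq Ce_3(g)$.
\item[(ii)] For every $\delta>0$ there is an $\epsilon>0$ such that $e_0(g)\leq\epsilon$ implies $e_3(\tilde g)\leq\delta$ and $|\tilde g-g|_g\leq\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
In an evolving orthonormal frame we have
\begin{equation}\label{evolution}
\partial_tR=\Delta R+\mathcal Q(R),
\end{equation}
where $\mathcal Q$ is an equivariant polynomial map. It vanishes on $\mathcal O$, because $g_X$ is stationary and has parallel curvature.

(i) Put $\delta=e_3(g)$. For $j\geq1$, every term in the evolution equation of $\nabla^jR$ contains a derivative of $R$. Therefore
$$
(\partial_t-\Delta)|\nabla^jR|^2\leq-2|\nabla^{j+1}R|^2+C\sum_{i=1}^j|\nabla^iR|^2.
$$
This holds on $[0,t_0]$ for $j\leq3$, and on $[t_0/2,t_0]$ for $j\leq12$. The maximum principle, applied to $\sum_{j=1}^3|\nabla^jR|^2$, gives $|\nabla^jR|\leq C\delta$ for $1\leq j\leq3$. Applied to
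$$
\sum_{j=1}^{12}b_j(t-t_0/2)^{j-1}|\nabla^jR|^2,\qquad b_1\gg b_2\gg\dots\gg b_{12}>0,
$$
it gives the same bound at time $t_0$ for $1\leq j\leq12$.

By \eqref{evolution}, $|\partial_tR|\leq C\delta+C\dist(R,\mathcal O)$. Hence $\dist(R,\mathcal O)\leq C\delta$ on $[0,t_0]$. So $\Ric+g$ is bounded by $C\delta$ in $\mathcal C^3$, and integrating \eqref{flow} completes the proof of (i).

(ii) The tensor $E=\Ric+g$ satisfies $\partial_tE=\Delta_LE-2E$, with $\Delta_L$ the Lichnerowicz Laplacian. By the maximum principle $|E|\leq Ce_0(g)$, and so $|\tilde g-g|_g\leq Ce_0(g)$.

Suppose that the other assertion fails for metrics $g_i$ with $e_0(g_i)\to0$. Choose points $x_i$ at which one of the quantities defining $e_3(\tilde g_i)$ stays away from zero. Pull back $g_i$ and $\tilde g_i$ by the exponential map of $g_i$ at $x_i$ to a tangent ball of fixed small radius. On a smaller ball there are harmonic coordinates in which the $g_i$ are uniformly positive and bounded in $\mathcal C^{1,1/2}$ \cite{JK}. We may assume that they converge in $\mathcal C^1$ to a metric $\hat g$.

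In these coordinates
$$
g_i^{ab}\partial_a\partial_bg_i+F(g_i,\partial g_i)=-2\Ric(g_i)
$$
with a universal smooth $F$. The right side converges uniformly to $2\hat g$. By interior elliptic estimates, $g_i\to\hat g$ in $W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$, and $\hat g$ is a smooth Einstein metric. Its curvature lies in $\mathcal O$ at every point. Such a metric is locally symmetric, as observed in \cite{TV}. Indeed, \eqref{evolution} gives $\Delta R=0$, and $|R|$ is constant, so
$$
0=\tfrac12\Delta|R|^2=|\nabla R|^2.
$$

The metrics $\tilde g_i$ also converge uniformly to $\hat g$. In particular they do not collapse, and all derivatives of their curvatures are bounded. A subsequence therefore converges smoothly near the centre, up to diffeomorphisms. The limit is isometric to $\hat g$ as a metric space, and hence as a Riemannian manifold. This contradicts the choice of $x_i$.
\end{proof}

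We can now prove Theorem \ref{pinching}.

\begin{proof}
(i) Let $g$ be complete with $e_3(g)$ small. Apply in turn Lemma \ref{smoothing}(i), Lemma \ref{dictionary}(ii), Lemma \ref{correction} and Lemma \ref{dictionary}(i). We obtain a smooth complete metric $g'$ with
$$
e_3(g')\leq C\theta\,e_3(g),\qquad \|g'-g\|_{\mathcal C^3(g)}\leq C'_\theta\,e_3(g),
$$
where $C$ does not depend on $\theta$. Fix $\theta$ so that $C\theta\leq1/2$.

Now let $g$ be the metric in the theorem. Given a small $\delta>0$, choose $\epsilon$ as in Lemma \ref{smoothing}(ii). Put $g_0=\tilde g$ and $g_{j+1}=g_j'$. Then
$$
e_3(g_j)\leq2^{-j}\delta,\qquad\|g_{j+1}-g_j\|_{\mathcal C^3(g_j)}\leq C2^{-j}\delta.
$$
By induction the norms $\mathcal C^3(g_j)$ are uniformly equivalent. So $g_j$ converges in $\mathcal C^3$ to a complete metric $g_\infty$ with
$$
\|g_\infty-g_0\|_{\mathcal C^3(g_0)}\leq C\delta,\qquad R\in\mathcal O,\qquad\nabla R=0.
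$$

Being Einstein, $g_\infty$ is smooth in harmonic coordinates. By Cartan's theorem there is an isometry from $(M,g_\infty)$ to a quotient $\Gamma\backslash X$. It is of class $\mathcal C^4$, since it intertwines connections of class $\mathcal C^2$. Approximate it by a smooth diffeomorphism in the fine $\mathcal C^4$-topology, and let $g_*$ be the pullback of the symmetric metric. Then
\begin{equation}\label{close}
\|g_0-g_*\|_{\mathcal C^3(g_*)}\leq C\delta,\qquad |g-g_*|_g\leq C\delta.
\end{equation}
This proves (i).

(ii) We use the following case of Bamler's theorem \cite[Theorem 1.1]{Bam}. Suppose that $X$ has no real or complex hyperbolic factor. If a metric on $X$ is close enough to $g_X$ in the sup norm, then the flow \eqref{flow} starting from it exists for all time, and it converges smoothly on compact sets to a metric isometric to $g_X$.

We also use that a complete Ricci flow of bounded curvature which starts from a K\"ahler metric stays K\"ahler for the same complex structure \cite{Shi2}. In particular $g_0$ is K\"ahler for the complex structure $J$ of $M$.

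Identify the universal cover of $(M,g_*)$ with $X$, and lift $g_0$ and $J$. By \eqref{close}, Bamler's theorem applies to $g_0$ when $\delta$ is small. His solution comes from a Ricci--DeTurck flow which stays uniformly close to $g_X$. As the initial metric is bounded in $\mathcal C^3$, its curvature is bounded on bounded time intervals. So $J$ is parallel along the flow, and hence for the limit metric, which is isometric to $g_X$.

The holonomy representation of $X$ is a sum of pairwise inequivalent irreducible representations, each with commutant $\mathbb C$. A parallel complex structure therefore agrees up to sign with the standard one on each irreducible factor. Every bounded symmetric domain is biholomorphic to its conjugate, and (ii) follows.
\end{proof}

\section{Two examples}\label{example}

We show that the bound on the rank in Theorem \ref{gap} cannot be lowered. By Lemma \ref{bergman}, the same then holds for Theorem \ref{pinching}(ii). Let $\mathbb F=\mathbb R$ or $\mathbb C$, let $m\geq2$, and put
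$$
V_\tau=\{x\in\mathbb F^m:|x|^2+\tau|x_1x_2|^2<1\}.
$$
For small $\tau>0$ this is a strongly convex domain which is not an ellipsoid. The following lemma is a standard scaling argument.

\begin{lemma}\label{scaling}
Let $s<1$. If $\tau$ is small enough, then for every $y\in V_\tau$ there is an $\mathbb F$-projective map $f$ with $f(y)=0$ and $sV_0\subset f(V_\tau)\subset V_0$.
\end{lemma}

\begin{proof}
It is enough to find such maps along a subsequence of any sequence $\tau_j\to0$, $y_j\in V_{\tau_j}$. If the $y_j$ stay in a compact subset of $V_0$, we use projective automorphisms of $V_0$ followed by dilations close to the identity.

Suppose that $\delta_j=\dist(y_j,bV_{\tau_j})\to0$. By Blaschke's rolling theorem, $V_{\tau_j}$ lies between two balls of radii $r_j^\pm\to1$ which are tangent at the boundary point nearest to $y_j$. Choose unitary affine coordinates in which this point is $0$ and $y_j=(\delta_j,0')$. The map $(x_1,x')\mapsto(x_1/\delta_j,x'/\sqrt{\delta_j})$ sends $y_j$ to $(1,0')$ and the two balls to
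$$
\{2r_j^\pm\operatorname{Re}x_1>\delta_j|x_1|^2+|x'|^2\}.
$$
In projective space both of these converge to $\{2\operatorname{Re}x_1>|x'|^2\}$. A fixed projective map takes this domain to $V_0$ and $(1,0')$ to $0$. A dilation close to the identity finishes the proof.
\end{proof}

\emph{Rank one.} Take $\mathbb F=\mathbb C$ and $m=n\geq2$. The lemma shows that $\inf S^{\mathbb B^n}_{V_\tau}\to1$ as $\tau\to0$. For small $\tau>0$ the domain $V_\tau$ is convex and circled, and it is not linearly equivalent to the ball. By Cartan's linearity theorem it is not biholomorphic to the ball.

\emph{Rank two.} Take $\mathbb F=\mathbb R$ and $m=n-1\geq2$. Let
$$
\mathcal K_\tau=\{t(1,y):t>0,\ y\in V_\tau\},\qquad\Omega_\tau=\mathbb R^n+i\mathcal K_\tau.
$$
These tubes are convex and biholomorphic to bounded domains. The tube $\Omega_0$ is biholomorphic to the Lie ball $D$, which is irreducible of rank two.

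Lift the maps of Lemma \ref{scaling} to linear maps of $\mathbb R^n$ and combine them with real translations. We see that any point of $\Omega_\tau$ is sent to $i(1,0)$ by an affine map which takes $\Omega_\tau$ into $\Omega_0$, and whose image contains the tube over the cone over $sV_0$. As $s\to1$ the latter tubes exhaust $\Omega_0$. Hence $\inf S^D_{\Omega_\tau}\to1$ as $\tau\to0$.

On the other hand, biholomorphic Siegel domains are linearly equivalent \cite{KMO}. For $\tau>0$ the cone $\mathcal K_\tau$ is not a linear image of the Lorentz cone $\mathcal K_0$, so $\Omega_\tau$ is not biholomorphic to $D$.

\end{document}
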